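# Failure of Yudovich uniqueness for the three-dimensional semi-geostrophic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the unforced semi-geostrophic system on $\mathbb T^3$ are not unique, even when the density stays arbitrarily close to $1$ and is initially continuous. The initial datum is a stationary solution, smooth away from one point. Its velocity has modulus of continuity $h|\log h|^\alpha$, where $\alpha>1$ is arbitrary. This range is sharp: a solution with log-Lipschitz velocity is unique among all bounded weak solutions.

## 1. Introduction

Write $y=(y_h,y_3)\in\mathbb R^2\times\mathbb R$ and $J(v_1,v_2,v_3)=(-v_2,v_1,0)$. Let $\rho$ be a probability density on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, bounded between two positive constants. There is a convex function $\Psi=\Psi[\rho]$, unique up to a constant, such that $\Psi-|y|^2/2$ is periodic and $\nabla\Psi$ pushes $\rho$ forward to Lebesgue measure [Co]. The semi-geostrophic system in dual variables is

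$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad v=J(\nabla\Psi-y),\qquad \det D^2\Psi=\rho. \tag{SG}$$

A *solution* will mean a distributional solution that is weak-$*$ continuous in time and bounded between two positive constants. This is the analogue of the class of bounded vorticities, in which Yudovich [Y] proved uniqueness for the planar Euler equations.

### Previous results

Global weak solutions go back to Benamou and Brenier [BB]. Solutions in physical variables were obtained by Cullen and Feldman [CF] and by Ambrosio, Colombo, De Philippis and Figalli [ACDF].

Loeper [L] proved local existence on $\mathbb T^3$ for Dini continuous densities, and uniqueness among Hölder continuous solutions. He recorded the uniqueness of weak solutions as an open question. Feldman and Tudorascu [FT] proved weak–strong uniqueness on $\mathbb T^2$ when the Legendre transform of $\Psi$ is uniformly convex for the strong solution, which makes its velocity $v$ Lipschitz. I know of no previous example of non-uniqueness for (SG) with an absolutely continuous density.

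For planar Euler, non-uniqueness with *unbounded* vorticity in $L^p$ was proved by Vishik [V] with a force. It was recently proved without a force by Choi [Ch], Coiculescu [C], and Hou, Qin, Song and Zhang [HQSZ].

### New results

**Theorem 1.** *Let $0<\beta<1/2$, $\alpha>1+\beta$ and $\delta>0$. There is a stationary solution $\bar\rho$ of (SG), smooth on $\mathbb T^3\setminus\{0\}$, with $|\bar\rho-1|\le\delta$ and*

$$|\bar\rho(y)-\bar\rho(y')|\le C|\log h|^{-\beta},\qquad |\bar v(y)-\bar v(y')|\le Ch|\log h|^{\alpha}\qquad (h=|y-y'|\le\tfrac12), \tag{1}$$

*and there is a global solution $\rho$ with $\rho(0)=\bar\rho$ that is not stationary on any interval $[0,t]$, $t>0$. In particular, the functions $\rho((t-s)_+)$, $s\ge0$, form a continuum of distinct solutions with the same datum.*

**Theorem 2.** *Let $\bar\rho$ be a solution on $[0,T]$ whose potential satisfies $|\nabla\bar\Psi(t,y)-\nabla\bar\Psi(t,y')|\le Ch\log(e+1/h)$, where $h=|y-y'|$. Then every solution with the same initial datum equals $\bar\rho$ on $[0,T]$.*

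The second bound in (1) will be proved for the full gradient $\nabla\bar\Psi$. Since $\beta$ may be arbitrarily small, the modulus $h|\log h|^\alpha$ for $\nabla\bar\Psi$ guarantees uniqueness **if and only if $\alpha\le1$**.

All the solutions in Theorem 1 are transported by measure-preserving flows. They are therefore renormalized and satisfy $|\rho-1|\le\delta$ at all times. They are also even in $y_3$, so they restrict to solutions in the slab $\mathbb T^2\times(-\frac12,\frac12)$ with rigid lids.

I do not claim that the non-stationary solutions remain continuous. The case of bounded densities on $\mathbb T^2$ is not settled here.

### The mechanism

The Monge–Ampère operator is invariant under unimodular linear maps, whereas $J$ sees only the horizontal variables. The matrix $\operatorname{diag}(L,L,L^{-2})$ has determinant one. Where $D^2\Psi$ equals this matrix, a suitably stretched vortex evolves $L$ times faster, with no increase in its amplitude.

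We nest unstable vortices of amplitudes $\epsilon_k\to0$. Each one slightly increases $L$ in its core, where the next one sits, and the growth rates $\epsilon_kL_k$ tend to infinity. A perturbation of a vortex excites the next larger one by near-resonance, and so travels from infinitely small scales to a fixed scale in finite time.

A relay of instabilities between vortices also drives [C] and [HQSZ], and [HQSZ] uses near-resonance of the second angular mode. In those works the acceleration comes from unbounded vorticity. Here it comes from the affine symmetry.

The solutions that we perturb to are not known to be regular. We control them through a convexity inequality of the type used in [G, FT], and we linearize the Monge–Ampère equation only against smooth test functions.

## 2. Preliminaries and proof of Theorem 2

Call a function or distribution *symmetric* if it is invariant under both $y_h\mapsto-y_h$ and $y_3\mapsto-y_3$. Both maps commute with $J$. We use two standard facts.

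**(F1) Flows.** The velocity of a solution is bounded, divergence free and, by convexity, in $L^\infty_tBV_y$. By Ambrosio's theorem [A], it has a measure-preserving flow $X_t$. The equation $\partial_tf+\operatorname{div}(fv)=0$ has a unique bounded solution for each bounded datum, and $f(t,X_t(y))=f(0,y)$ almost everywhere.

**(F2) Compactness and existence** (see [BB] and [L, §2]). A sequence of solutions with common positive upper and lower bounds has a subsequence converging weak-$*$ at every time to a solution. By stability of optimal maps, the uniformly bounded velocities converge in $L^2$ at every time.

A global solution for a given datum is obtained by the same compactness argument from the following scheme: on $[jh,(j+1)h]$, transport the density by a radial mollification, at scale $h$, of its velocity at time $jh$. The scheme preserves symmetry, so symmetric data have symmetric global solutions.

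**Proof of Theorem 2.** Let $\rho$ be another solution, and lift the two flows $X,\bar X$ to $\mathbb R^3$. Put
$$\xi=X-\bar X,\qquad g=\nabla\Psi(X),\qquad \bar g=\nabla\bar\Psi(\bar X).$$
Let $P,\bar P$ be the Legendre transforms of $\Psi,\bar\Psi$. Integrals are taken over a period cell against $\rho(0)$.

Both $g$ and $\bar g$ push $\rho(0)$ to Lebesgue measure on the torus, and $\bar P-P$ is periodic. Since $X\in\partial P(g)$,
$$\int\bar P(g)-\bar P(\bar g)=\int P(g)-P(\bar g)\le\int X\cdot(g-\bar g).$$
For any $z$, the inequality $\bar P(g)\ge(\bar X+z)\cdot g-\bar\Psi(\bar X+z)$ and the hypothesis give
$$\bar P(g)-\bar P(\bar g)\ge(\bar X+z)\cdot(g-\bar g)-C|z|^2\log(e+1/|z|).$$
Choose $z=\xi+J^T\xi$ and combine the two inequalities. Since $\xi\cdot J\xi=0$,
$$\frac12\frac d{dt}\int|\xi|^2=\int\xi\cdot J(g-\bar g)\le C\int|\xi|^2\log(e+|\xi|^{-2}).$$
The function $s\log(e+1/s)$ is concave. Jensen's inequality and Osgood's lemma give $\xi=0$. ∎

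## 3. An unstable vortex

Let $\partial_\theta=Jx\cdot\nabla$. If $\phi$ is smooth and axisymmetric about the vertical axis, then $J\nabla\phi\cdot\nabla=\Omega[\phi]\partial_\theta$, where $\Omega[\phi]=|x_h|^{-2}x_h\cdot\nabla_h\phi$ is smooth. The pairing $\langle\cdot,\cdot\rangle$ is complex bilinear.

Let $\mathcal H$ be the space of complex symmetric distributions in $H^{-3}(\mathbb R^3)$ supported in $\bar B_4$. It is the orthogonal sum of the angular modes $\mathcal H_m=\{\partial_\theta f=imf\}$, with $m$ even.

Take a symmetric, axisymmetric $\phi\in C_c^\infty(B_2)$ and $\epsilon\ge0$, with $\epsilon\phi$ small in $C^{10}$. Put
$$q=\epsilon^{-1}\big(\det(\mathrm{Id}+\epsilon D^2\phi)-1\big),\qquad \Delta'=\operatorname{div}\big(\operatorname{cof}(\mathrm{Id}+\epsilon D^2\phi)\nabla\,\cdot\,\big),$$
with $q=\Delta\phi$ if $\epsilon=0$. The inverse of $\Delta'$ that decays at infinity is
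$$G=\Delta^{-1}\big(\mathrm{Id}+(\Delta'-\Delta)\Delta^{-1}\big)^{-1}.$$
By the Neumann series, $G$ is symmetric for the pairing, and for $|s|\le3$ it maps $H^s$ distributions supported in $\bar B_4$ to $H^{s+2}_{loc}$. Define
$$\mathcal L[\epsilon,\phi]=-\Omega[\phi]\partial_\theta+K,\qquad K=\Omega[q]\partial_\theta G.$$
The operator $K$ is compact on $\mathcal H$ and preserves each $\mathcal H_m$. In operator norm it is a locally Lipschitz function of $(\epsilon,\phi)\in\mathbb R\times C^{10}$.

Let $Q=(x_1+ix_2)^2$.

**Lemma 3.** *There are $a\in(0,1/8)$ and a radial $\psi\in C_c^\infty(B_2)$, constant on $B_{4a}$, such that $\mathcal L=\mathcal L[0,\psi]$ and $q=\Delta\psi$ have the following properties.*

*(i) On $\mathcal H_2$ there is an algebraically simple eigenvalue $\lambda$ with $1/4<\operatorname{Re}\lambda<1$. Apart from $\lambda$ on $\mathcal H_2$ and $\bar\lambda$ on $\mathcal H_{-2}$, the spectrum on each $\mathcal H_m$ has real part at most $1/6$.*

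*(ii) The spectral projection for $\lambda$ is $f\mapsto\langle f,\varphi\rangle\mathbf e$, where $\varphi\in H^3$ and $\langle\mathbf e,\bar Q\rangle\ne0$. Near the origin, $\Delta^{-1}(-\Omega[q]\partial_\theta\varphi)=c_*\bar Q$ with $c_*\ne0$.*

**Proof.** We smooth a piecewise constant vortex, as is done in the plane in [CFMS]. Let $a_0=4a$, $a_1=1$ and $a_2=4^{1/3}$. Let $h_i(r)$ be smooth and nonincreasing, equal to $1$ for $r\le a_i$ and to $0$ for $r\ge a_i+a$. Put
$$q=\sum_{i=0}^2c_ih_i(|x|),\qquad c_1=4,$$
where $c_0,c_2$ are determined by $\sum c_i=0$ and $\int_{\mathbb R^3}q=0$. As $a\to0$, we have $c_0\to-3$ and $c_2\to-1$.

The function $\psi=\Delta^{-1}q$ has the required support and is constant on $B_{4a}$. Its angular velocity is $\Omega(r)=r^{-3}\int_0^rq(s)s^2ds$.

On $\mathcal H_m$, the operator $\mathcal L$ is a compact perturbation of multiplication by $-im\Omega$. Its spectrum in the open right half-plane thus consists of isolated eigenvalues of finite multiplicity. The eigenvalue equation and elliptic regularity show that each generalized eigenfunction is $q'(r)$ times a smooth function.

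Expand in spherical harmonics $Y_{\ell m}$. By symmetry, $\ell$ is even. The multipole expansion of the Newtonian kernel gives
$$\mathcal L\big(r^{-3/2}q'z\,Y_{\ell m}\big)=-im\,r^{-3/2}q'\,(T_\ell z)\,Y_{\ell m},$$
$$T_\ell z(r)=\Omega(r)z(r)+\frac1{2\ell+1}\int\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^{\ell+1/2}z(s)q'(s)\,ds.$$
So it suffices to study $T_\ell$ on $L^2(|q'|dr)$.

This space is the orthogonal sum of three spaces, one for each shell $[a_i,a_i+a]$. The diagonal blocks of $T_\ell$ are self-adjoint, because $q'$ has one sign on each shell. For $i<j$, the blocks $(i,j)$ and $(j,i)$ have norm at most
$$\frac{\sqrt{|c_ic_j|}}{2\ell+1}\Big(\frac{a_i+a}{a_j}\Big)^{\ell+1/2}.$$
Hence, uniformly for $\ell\ge4$ and $|m|\le\ell$, each eigenvalue $c$ of $T_\ell$ satisfies
$$|m\operatorname{Im}c|\le4^{-3/2}+o(1)=\tfrac18+o(1)\qquad(a\to0).$$

Now take $\ell=2$. On shell $1$ we have $\Omega\to1$, and on shell $2$ we have $\Omega\to0$. Up to an error $o(1)$ in operator norm, $T_2$ is therefore the orthogonal sum of a self-adjoint operator and the matrix
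$$\frac15\begin{pmatrix}1&2\cdot4^{-5/6}\\-2\cdot4^{-5/6}&1\end{pmatrix},$$
which acts on the normalized indicators of shells $1$ and $2$. This comparison operator is normal, so its resolvent is bounded by the reciprocal distance to its spectrum. It follows that $T_2$ has exactly one simple eigenvalue near each of $\frac15\pm\frac25i\,4^{-5/6}$, and that the rest of its spectrum is within $o(1)$ of $\mathbb R$. Since $\frac45\,4^{-5/6}=0.2519\ldots$, statement (i) holds for small $a$.

For (ii), write $\lambda=-2ic$ and $\Delta^{-1}\mathbf e=\phi(r)Q/r^2$. The eigenvalue equation becomes
$$\phi''+\frac2r\phi'-\frac6{r^2}\phi=\frac{q'}{r(\Omega-c)}\phi.$$
This ODE is regular on $(0,\infty)$, so $\phi$ vanishes on no interval. Thus $\phi$ is a nonzero multiple of $r^2$ near zero and a nonzero multiple of $r^{-3}$ for $r>2$. The latter fact says that $\langle\mathbf e,\bar Q\rangle\ne0$.

The function $(\Omega-c)^{-1}\phi\,\bar Q/r^2$ is an eigenfunction, with eigenvalue $\lambda$, of the transpose $\mathcal L^T=\partial_\theta(\Omega-\Delta^{-1}\Omega[q])$. We may therefore take $\varphi$ to be a multiple of it. Near zero, $\Omega=0$, and so $\Delta^{-1}(-\Omega[q]\partial_\theta\varphi)=\lambda\varphi$ is a nonzero multiple of $\bar Q$. ∎

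## 4. The stationary solution

Fix $\mu>2$ with $\beta\mu<1$. A large integer $n_0$ will be chosen last. Unless otherwise stated, constants $C$ depend only on $\alpha,\beta,\mu,\psi$ and fixed cutoffs. For $k\ge n_0$, set
$$r_k=e^{-k^\mu},\qquad \epsilon_k=k^{-\beta\mu},\qquad L_k=(k/n_0)^{\alpha\mu},\qquad \nu_k=\epsilon_kL_k,$$
$$A_k=\operatorname{diag}(L_k,L_k,L_k^{-2}),\qquad S_k=r_k\operatorname{diag}(1,1,L_k^{3/2}),$$
$$I_k=r_k^2\det S_k,\qquad \kappa_k=I_{k+1}/I_k.$$
For $k=n_0-1$ use the same definitions, but with $r_k=L_k=1$. For $k\ge n_0$ we have $\log(1/\kappa_k)\sim5\mu k^{\mu-1}$. In particular, $\kappa_k$ and $r_k/r_{k-1}$ decay faster than any exponential in $k$.

By *frame $k$* we mean that we use the coordinate $x=S_k^{-1}y$ and divide potentials by $L_kr_k^2$. This change preserves the equation $\det D^2\Psi=\rho$ and turns the Hessian $A_k$ into $\mathrm{Id}$. The particle equation becomes
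$$\dot x=L_kJ\nabla\Psi-Jx. \tag{2}$$
Compactly supported functions of $y$ are extended periodically. On the rescaled torus, $|x|$ denotes the distance to the origin.

Fix a radial cutoff $\chi_0\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and put
$$\psi_k=\psi+\frac{\chi_0}{2\epsilon_k}\,x\cdot(A_k^{-1}A_{k+1}-\mathrm{Id})x.$$
In every $C^j$ norm,
$$\psi_k-\psi=O(k^{\beta\mu-1}),\qquad \|\psi_k-\psi_{k-1}\|+|\epsilon_k-\epsilon_{k-1}|=o(1/k). \tag{3}$$
Let $q_k,\Delta_k,G_k,K_k,\mathcal L_k$ be the objects of Section 3 for the pair $(\epsilon_k,\psi_k)$. The function $q_k$ has zero integral. It is supported in $\{4a\le|x|\le2\}$, because $\det(A_k^{-1}A_{k+1})=1$.

Define
$$\bar\Psi_n(y)=\frac{|y|^2}2+\sum_{k=n_0}^n\nu_kr_k^2\,\psi_k(S_k^{-1}y).$$
We have $S_kB_4\subset S_{k-1}B_{a/2}$. By induction, $\bar\Psi_{k-1}$ equals $\frac12y\cdot A_ky$ plus a constant on $S_{k-1}B_{4a}$. On that set, in frame $k$,
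$$\bar\Psi_k=\tfrac12|x|^2+\epsilon_k\psi_k+\text{const}. \tag{4}$$
Consequently $\bar\Psi_n$ is smooth and uniformly convex, $D^2\bar\Psi_n\le2L_n\mathrm{Id}$, and
$$\bar\rho_n:=\det D^2\bar\Psi_n=1+\sum_{k=n_0}^n\epsilon_k\,q_k\circ S_k^{-1}.$$
The velocity is azimuthal near the origin and zero elsewhere, so $\bar\rho_n$ is stationary. By (F2), so is the uniform limit $\bar\rho$. It is smooth away from the origin, and $|\bar\rho-1|\le C\epsilon_{n_0}\le\delta$.

Let us check (1); here the constants may depend on $n_0$. The summands of $\bar\rho$ have disjoint supports, so its modulus of continuity is at most $C\sup_k\epsilon_k\min(1,h/r_k)$. Since $\epsilon_k=|\log r_k|^{-\beta}$, treating $r_k\le\sqrt h$ and $r_k>\sqrt h$ separately gives the first bound.

On $S_kB_2\setminus S_{k+1}B_2$ we have $|D^2\bar\Psi|\le CL_k\le C|\log|y||^\alpha$. Integrating along segments gives the second bound, for the whole of $\nabla\bar\Psi$.

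We record one more consequence of (4). Consecutive frames differ by a dilation and a uniformly bounded distortion. Hence, for $n_0\le k\le n$, on $S_{k-1}B_{2a}$ and in frame $k$,
$$|D^2\bar\Psi_n|+|(D^2\bar\Psi_n)^{-1}|+|x|\,|D^3\bar\Psi_n|\le C^{n-k+1}. \tag{5}$$
For $k=n_0-1$ this holds on the whole torus.

**Lemma 4.** *There are eigenvalues $\lambda_k\to\lambda$ of $\mathcal L_k$ on $\mathcal H_2$, with spectral projections $\langle\cdot,\varphi_k\rangle\mathbf e_k$, such that $\mathbf e_k\to\mathbf e$ in $\mathcal H$ and $\varphi_k\to\varphi$ in $H^3$. The $\varphi_k$ are symmetric and have angular mode $-2$. The $\mathbf e_k$ are uniformly bounded functions supported in $\{4a\le|x|\le2\}$. If $\Pi_k$ is the sum of this projection and its conjugate, then*
$$\|e^{t\mathcal L_k}(\mathrm{Id}-\Pi_k)\|_{\mathcal H\to\mathcal H}\le Ce^{t/5}\qquad(t\ge0). \tag{6}$$
*Moreover, for $k>n_0$, the numbers $\Lambda_k=\nu_k\lambda_k-2i(L_k-1)$ and $\gamma_k=\operatorname{Re}\Lambda_k$ satisfy*
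$$\gamma_{k-1}\le(1-2/k)\gamma_k,\qquad |\Lambda_k-\Lambda_{k-1}|\le C\nu_kk^{\beta\mu-1}. \tag{7}$$

**Proof.** The transport group generated by $-\Omega[\psi_k]\partial_\theta$ has norm at most $C(1+t)^3$, uniformly in $k$. Also $K_k\to K$ in norm, and $K$ is compact. Hence $K_k$ is as small as we wish on $\bigoplus_{|m|>m_0}\mathcal H_m$, for a fixed large $m_0$ and all large $k$. Gronwall's inequality gives (6) on this subspace.

On each of the finitely many remaining modes, $\mathcal L_k\to\mathcal L$ in operator norm. Lemma 3 and Cauchy integrals of the resolvent give (6) and the convergence of the eigendata. The bound on $\mathbf e_k$ and its support follow by iterating
$$\mathbf e_k=2i\big(\lambda_k+2i\Omega[\psi_k]\big)^{-1}\Omega[q_k]G_k\mathbf e_k.$$

A simple eigenvalue depends Lipschitz continuously on the operator, so (3) gives $\lambda_k-\lambda_{k-1}=o(1/k)$. Therefore
$$\gamma_{k-1}/\gamma_k=1-(\alpha-\beta)\mu/k+o(1/k),$$
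where $(\alpha-\beta)\mu>2$. Finally, $|\Lambda_k-\Lambda_{k-1}|\le CL_k/k$. This proves (7). ∎

## 5. Estimates for nearby weak solutions

Let $R\ge1$ be a constant, to be fixed before $n_0$. For $N>n_0$, let $\rho$ be any symmetric global solution with
$$\rho(0)=\bar\rho_N+2R\kappa_N\epsilon_N(\operatorname{Re}\mathbf e_N)\circ S_N^{-1}. \tag{8}$$
Then $1/2\le\rho\le2$. All estimates below are uniform in $N$.

Write $\rho=1+\sum_{k=n_0}^N\rho_k$, where $\rho_k$ is transported by $v$ from the datum $\epsilon_kq_k\circ S_k^{-1}$. The extra term in (8) is included in $\rho_N$. In frame $k$, write $\rho_k=\epsilon_k(q_k+f_k)$. By (F1), each $f_k$ is symmetric, has zero integral, and satisfies $|f_k|\le C$.

Fix a radial cutoff $\zeta$ supported in $\{a<|x|<4\}$ and equal to $1$ on $\{2a\le|x|\le3\}$. Define
$$g_k=\zeta f_k,\qquad E_k=I_k\|g_k\|_{\mathcal H},\qquad b_k=I_k\langle g_k,\varphi_k\rangle.$$
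The quantities $E_k$ and $b_k$ are continuous in time. With $\varrho(y)=\operatorname{dist}(y_h,\mathbb Z^2)$, define also
$$V(t)=I_{N+1}^{1/2}+\int_0^t\|v\cdot\nabla\varrho\|_{L^2(\mathbb T^3)}\,dt',\qquad V_k=V/I_k^{1/2}.$$

### 5.1. Displacement

**Lemma 5.** *In frame $k$, the following hold.*

*(i) $\|f_k\|_{L^2}\le CV_k$. The set $\Sigma_k=\{f_k\ne0,\ \zeta\ne1\}$ satisfies $\int_{\Sigma_k}(1+|x|^2)\,dx\le CV_k^2$.*

*(ii) The function $\rho_{>k}=\sum_{j>k}\rho_j$ has zero integral and is bounded by $C\epsilon_k$. It vanishes outside a set $\Sigma$ with $|\Sigma|\le C\kappa_k^{3/5}$ and $\int_\Sigma|x|^2dx\le C(\kappa_k+V_k^2)$.*

*(iii) The part of $S_{k-1}B_a$ where $\sum_{j<k}\rho_j\ne0$ has $dx$-measure at most $C(r_k/r_{k-1})^2V_k^2$.*

**Proof.** The displacement $d=|\varrho\circ X_t-\varrho|$ satisfies $\|d\|_{L^2(dy)}\le V$, and the flow preserves $y_3$. In frame $k$, the distance of a particle from the axis, and hence from the origin, changes by at most $d/r_k$. Moreover $\|d/r_k\|_{L^2(dx)}\le V_k$.

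Since $q_k$ is Lipschitz and axisymmetric,
$$|f_k(t)\circ X_t|\le|f_k(0)|+Cd/r_k.$$
Only $f_N(0)$ is nonzero, and its $L^2$ norm is at most $CR\kappa_N\le V_N(0)$. A particle in $\Sigma_k$ started in $\{4a\le|x|\le2\}$, so its current position satisfies $1+|x|\le Cd/r_k$. This proves (i).

The particles in (ii) started in $\{|x|\le C\kappa_k^{1/5}\}$, and the flow preserves measure. The particles in (iii) have $d\ge ar_{k-1}$, so Chebyshev's inequality applies. ∎

### 5.2. Energy

For the rest of this section fix $n$ with $n_0<n\le N$. Let $w=\Psi[\rho]-\bar\Psi_n$, normalized to have mean zero, and put
$$w_k=(\nu_kr_k^2)^{-1}\,w\circ S_k.$$
Thus $\Psi=\bar\Psi_n+\epsilon_kw_k$ in frame $k$. Let $P,\bar P$ be the Legendre transforms of $\Psi,\bar\Psi_n$, and define
$$\begin{aligned}\mathcal D(y)&=\bar P(\nabla\Psi(y))+\bar\Psi_n(y)-y\cdot\nabla\Psi(y)\\&=\sup_z\big\{z\cdot\nabla w(y)-[\bar\Psi_n(y+z)-\bar\Psi_n(y)-z\cdot\nabla\bar\Psi_n(y)]\big\}.\end{aligned} \tag{9}$$
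Under a change of frame, $\mathcal D$ scales as a potential. Set
$$W^2=\frac1{\epsilon_n\nu_n}\int\rho\,\mathcal D\,dy,\qquad Z=I_{n+1}+V^2+W^2,$$
$$M_k=\prod_{j=k}^{n-1}j^2,\qquad E=E^{(n)}=\max_{n_0\le k\le n}\frac{E_k}{M_k}.$$

Since $D^2\bar\Psi_n\le2L_n\mathrm{Id}$, formula (9) gives $|\nabla w|^2\le4L_n\mathcal D$. The stationary velocity is orthogonal to $\nabla\varrho$. Hence
$$\dot V\le\|\nabla w\|_{L^2}\le C\nu_nW. \tag{10}$$

**Lemma 6.** *At any time at which $V^2\le I_n$ and $E\le I_n$,*
$$W\le C\mathcal N,\qquad \mathcal N:=I_{n+1}^{1/2}+V^{2/3}E^{1/3}I_n^{-1/6}+V^{5/3}I_n^{-1/3}. \tag{11}$$
*Let $\mathcal O_k=S_k^{-1}S_{k-1}B_a$ for $k\ge n_0$, and $\mathcal O_{n_0-1}=\mathbb T^3$. Then also*
$$I_k\|\nabla w_k\|_{L^2(\mathcal O_k)}^2\le C^{n-k+1}W^2\qquad(n_0-1\le k\le n). \tag{12}$$

**Proof.** We have $\mathcal D=(\bar P-P)(\nabla\Psi)-w$. Young's inequality gives $(\bar P-P)(\nabla\bar\Psi_n)\le w$. Integrating the first relation against $\rho$ and the second against $\bar\rho_n$, we obtain
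$$\int\rho\,\mathcal D\le-\int w(\rho-\bar\rho_n).$$
Therefore
$$W^2\le I_n\big|\langle w_n,f_n+\rho_{>n}/\epsilon_n\rangle\big|+n^C\sum_{k<n}I_k|\langle w_k,f_k\rangle|. \tag{13}$$
By (10) and the Sobolev inequality on $\mathbb T^3$,
$$I_k^{1/2}\big(\|w_k\|_{L^6}+\|\nabla w_k\|_{L^2}\big)\le n^CW. \tag{14}$$
Interpolation between $L^2$ and $H^{-3}$, together with Lemma 5, gives
$$\|g_k\|_{H^{-1}}\le CV_k^{2/3}(E_k/I_k)^{1/3},\qquad \|(1-\zeta)f_k\|_{L^{6/5}}\le CV_k^{5/3}. \tag{15}$$
The last term of (13) is thus at most
$$n^CW\mathcal N\sum_{k<n}M_k^{1/3}(I_n/I_k)^{1/6}\le W\mathcal N,$$
because $j^{2/3}\kappa_j^{1/6}\le e^{-j}$.

For the first term of (13), put
$$\Gamma=I_n^{1/2}\big(\|w_n\|_{L^6(B_{e^n})}+\|\nabla w_n\|_{L^2(B_4)}\big).$$
By (15) and the bound $\|\rho_{>n}/\epsilon_n\|_{L^{6/5}}\le C\kappa_n^{1/2}$, the ball $B_{e^n}$ contributes at most $C\Gamma\mathcal N$. Outside this ball, the integrand vanishes off a set of measure at most $Ce^{-2n}(\kappa_n+V_n^2)$. By (14), that part contributes at most $W\mathcal N$. Hence
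$$W^2\le C(\Gamma+W)\mathcal N. \tag{16}$$

Combining (14) and (16) gives the preliminary bound $W\le n^CI_n^{1/2}$. For each $y_0$, the function $w+L_n|y-y_0|^2$ is convex. The gradient of a convex function at the center of a ball is bounded by a constant times the average of its modulus over the ball. Using balls of radius $r_n$, we find
$$\|\nabla w\|_\infty\le C\big(L_nr_n+r_n^{-3/2}\|\nabla w\|_{L^2}\big)\le n^Cr_n.$$

Now apply (9) in frame $k\ge n_0$, at a point of $\mathcal O_k$, with $z=\epsilon_k\nabla w_k/C^{n-k+1}$ and the constant of (5). In the original coordinates, this displacement has length at most $n^Cr_n<ar_{k-1}$. The segment therefore stays in the region where (5) holds, and
$$\epsilon_k^2|\nabla w_k|^2\le2C^{n-k+1}\mathcal D.$$
For $k=n_0-1$ the same inequality holds with no restriction on $z$. Integration proves (12).

Finally, $B_{e^{2n}}\subset\mathcal O_n$. The Sobolev–Poincaré inequality on this ball gives
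$$\|w_n\|_{L^6(B_{e^n})}\le C\|\nabla w_n\|_{L^2(\mathcal O_n)}+e^{-n/2}\|w_n\|_{L^6}.$$
By (12) and (14), $\Gamma\le CW$. Now (16) yields (11). ∎

### 5.3. Linearization of the Monge–Ampère equation

For $k\ge n_0$, let $\mathcal X_k$ be the space of symmetric $H^2(\mathbb R^3)$ functions with zero integral and support in $\bar B_2$. For $k=n_0-1$, let $\mathcal X_k$ consist of the symmetric mean-zero functions in $H^2(\mathbb T^3)$, and put $G_k=\Delta_{\mathbb T^3}^{-1}$ and $g_k=0$. Define
$$F_k=I_k\sup\{|\langle w_k,\chi\rangle|:\chi\in\mathcal X_k,\ \|\chi\|_{H^2}\le1\}.$$

**Lemma 7.** *Assume $V^2,E\le I_n$. Let $n_0-1\le k\le n$, let $\chi\in\mathcal X_k$ have norm at most $1$, and put $u=G_k\chi$. For $k<j\le n$, define*
$$u_j(x)=\frac{\epsilon_jr_k^2}{\epsilon_kr_j^2}\big(u(S_k^{-1}S_jx)-u(0)\big),\qquad \chi_j=(\Delta-\Delta_j)u_j\in\mathcal X_j.$$
*Then $\|u_j\|_{H^4(B_4)}\le C^{j-k}$ and $\|\chi_j\|_{H^2}\le C^{j-k}\epsilon_j$, and*
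$$\begin{aligned}I_k\langle w_k,\chi\rangle={}&I_k\langle g_k,u\rangle+\sum_{j=k+1}^nI_j\big(\langle g_j,u_j\rangle+\langle w_j,\chi_j\rangle\big)\\&+O\big(C^{n-k}Z+(r_k/r_{k-1})^5F_{k-1}\big).\end{aligned} \tag{17}$$
*The term with $F_{k-1}$ is absent when $k=n_0-1$.*

**Proof.** We work in frame $k$.

*The test function.* The function $u$ is bounded in $H^4_{loc}\subset C^2$, and $\nabla u(0)=0$ by symmetry. This bounds $u_j$ in $C^2(B_4)$. Scaling gives $\|D^4u_j\|_{L^2(B_4)}\le C^{j-k}(r_j/r_k)^{1/2}$. The stated bounds on $u_j$ and $\chi_j$ follow.

If $k\ge n_0$, then $u$ is harmonic outside $B_2$, is even, and has zero flux. Thus $|D^iu|\le C_i|x|^{-3-i}$ for $|x|\ge3$. Put
$$U=u\,\vartheta(S_{k-1}^{-1}S_kx),$$
where $\vartheta\in C_c^\infty(B_a)$ is radial and equals $1$ on $B_{a/2}$. If $k=n_0-1$, put $U=u$. In both cases $U$ is supported in $\mathcal O_k$, and
$$|U|+|D^2U|\le C,\qquad |\nabla U|\le C\min(1,|x|).$$

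*The source.* Let $\sigma=(\rho-\bar\rho_n)/\epsilon_k$. Split it into the contributions of the levels $j<k$, of each level $k\le j\le n$, and of $\rho_{>n}$. For the levels greater than $k$, zero mass allows us to replace $U$ by $U-U(0)=O(|x|^2)$.

The measure $I_k|x|^2dx$ equals $(|y_h|^2+L_k^{-3}y_3^2)\,dy$. For $j\ge k$ it is therefore at most $C^{j-k}$ times the corresponding measure in frame $j$. Lemma 5 now gives
$$I_k\int U\sigma=I_k\langle g_k,u\rangle+\sum_{j=k+1}^nI_j\langle g_j,u_j\rangle+O(C^{n-k}Z), \tag{18}$$
$$I_k\int\sigma^2|\nabla U|^2\le C^{n-k+1}Z. \tag{19}$$
Here part (i) of that lemma handles the levels $k\le j\le n$, including the removal of $(1-\zeta)f_j$. Part (ii) handles $\rho_{>n}$. Part (iii) handles the levels $j<k$, since $r_k/r_{k-1}\le\epsilon_k$.

*The nonlinear identity.* Let $H=U\circ\nabla\bar P$, a periodic $C^2$ function. The maps $\nabla\Psi$ and $\nabla\bar\Psi_n$ push $\rho$ and $\bar\rho_n$ to the same measure. Hence
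$$\int\big(H(\nabla\Psi)-H(\nabla\bar\Psi_n)\big)\rho=-\epsilon_k\int U\sigma.$$
We may assume that $U$ is real. By (5) and the bounds on $U$, we have $\pm D^2H\le C^{n-k+1}D^2\bar P$ everywhere. Taylor's formula and the first line of (9) then give
$$\big|H(\nabla\Psi)-H(\nabla\bar\Psi_n)-\epsilon_k\nabla U\cdot(D^2\bar\Psi_n)^{-1}\nabla w_k\big|\le C^{n-k+1}\mathcal D.$$
In this frame, $I_k\int\rho\mathcal D\,dx\le C^{n-k}\epsilon_k^2W^2$.

In the linear term, replace $\rho$ by $\bar\rho_n$. The error is controlled by (5), (12), (19) and the Cauchy–Schwarz inequality. Since $\bar\rho_n(D^2\bar\Psi_n)^{-1}=\operatorname{cof}D^2\bar\Psi_n$, integration by parts yields
$$I_k\langle w_k,\mathcal A_nU\rangle=I_k\int U\sigma+O(C^{n-k}Z),\qquad \mathcal A_j:=\operatorname{div}(\operatorname{cof}D^2\bar\Psi_j\nabla\,\cdot\,). \tag{20}$$

*The operator.* Write
$$\mathcal A_nU=\mathcal A_kU+\sum_{j=k+1}^n(\mathcal A_j-\mathcal A_{j-1})U.$$
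To change frames we use the identity $I_k\langle w_k,f\rangle=\nu_k^{-1}\int w\,(f\circ S_k^{-1})\,dy$.

By (4), $\mathcal A_kU=\chi+\chi'$, where $\chi'$ comes from the cutoff. Regarded as a function in frame $k-1$, it belongs to $\mathcal X_{k-1}$. By the decay of $u$, its norm there is at most $C(r_k/r_{k-1})^5$. This gives the last error in (17).

In frame $j$, the function $(\mathcal A_j-\mathcal A_{j-1})U$ equals $(\nu_k/\nu_j)(\Delta_j-\Delta)u_j$. It therefore contributes $-I_j\langle w_j,\chi_j\rangle$ to the left side of (20). Together with (18), this proves (17). ∎

### 5.4. Evolution of the vortices

Put $\tilde Z=Z+e^{-n}E$.

**Lemma 8.** *For $n_0\le k\le n$,*
$$\partial_tg_k=\big(\nu_k\mathcal L_k-(L_k-1)\partial_\theta\big)g_k+\nu_kh_k, \tag{21}$$
*where, whenever $V^2,E\le I_n$,*
$$I_n\|h_n\|_{\mathcal H}\le C\tilde Z,\qquad I_k\|h_k\|_{\mathcal H}\le Ck^{-2}M_k(E+Z)\quad(k<n), \tag{22}$$
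$$I_{n-1}\langle h_{n-1},\varphi_{n-1}\rangle=I_n\langle g_n,\Xi_n\rangle+O(\tilde Z). \tag{23}$$
*The functions $\Xi_n$ are independent of time, have angular mode $-2$, and converge to $c_*\bar Q$ in $H^3(B_4)$ as $n\to\infty$.*

**Proof.** On the support of $\zeta$, (2) and (4) show that the velocity in frame $k$ is
$$(L_k-1)Jx+\nu_kJ\nabla(\psi_k+w_k).$$
Multiply the transport equation for $q_k+f_k$ by $\zeta$. This gives (21), with
$$\langle h_k,\phi\rangle=\langle w_k,\chi\rangle-\langle g_k,G_k\chi\rangle+\int f_k\,J\nabla w_k\cdot\nabla(\zeta\phi),\qquad \chi=-\Omega[q_k]\partial_\theta\phi. \tag{24}$$
For symmetric $\phi$ in the unit ball of $H^3$, the function $\chi$ is bounded in $\mathcal X_k$. By Lemma 5 and (12), $I_k$ times the last integral is $O(C^{n-k}Z)$.

Let $F=\max_{n_0-1\le k\le n}F_k/M_k$. For large $n_0$,
$$\sum_{j>k}C^{j-k}M_j\le C'k^{-2}M_k,\qquad (r_k/r_{k-1})^5M_{k-1}\le e^{-2k}M_k.$$
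Thus (17) implies $F\le C(E+Z)+F/2$, and so $F\le C(E+Z)$. Substituting this bound into (17) and (24) proves (22).

For (23), apply (17) with $k=n-1$ and $\chi=-\Omega[q_{n-1}]\partial_\theta\varphi_{n-1}$. Then apply (17) at level $n$ to the resulting $\chi_n$. This gives (23) with
$$\Xi_n=u_n+G_n\chi_n.$$
All these operations commute with horizontal rotations, so $\Xi_n$ has mode $-2$.

By Lemmas 3 and 4, $G_{n-1}\chi$ converges in $H^4(B_4)$ to a function equal to $c_*\bar Q$ near zero. The rescaling $u\mapsto u_n$ is uniformly bounded on symmetric $H^4$ functions, and it multiplies $\bar Q$ by $\epsilon_n/\epsilon_{n-1}$. Hence $u_n\to c_*\bar Q$. Finally, $G_n\chi_n=O(\epsilon_n)$. ∎

## 6. The cascade

We say that $(\mathrm P_n)$ holds at a given time if
$$V^2\le I_{n+1},\qquad E^{(n)}\le n^2I_{n+1},\qquad |b_n|\ge RI_{n+1}.$$

**Proposition 9.** *If $R$ is large enough, and then $n_0$ is large enough, the following holds for all $n_0<n\le N$. If $(\mathrm P_n)$ holds at time $T$, then $(\mathrm P_{n-1})$ holds at some time in $(T,T+Cn^{\mu-1}/\nu_n]$.*

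**Proof.** Use the time $\tau=\nu_n(t-T)$. Divide $V^2,W^2,Z,\tilde Z,E,E_k,b_k$ by $I_n$, keeping the same names. Write
$$\kappa=\kappa_n,\qquad \Lambda=\Lambda_n/\nu_n,\qquad \gamma=\operatorname{Re}\Lambda\in(\tfrac14,1),\qquad \gamma'=(1-1/n)\gamma.$$
Define
$$\Theta_0=|b_n(0)|e^{\gamma\tau},\qquad \Theta_1=n^2\kappa e^{\gamma'\tau},\qquad \Theta=\Theta_0+\Theta_1.$$
We will choose constants in this order: $C_0\ge4$, then $R$ large and $\eta>0$ small, and finally $n_0$.

Let $\tau_*$ be defined by $\Theta_0(\tau_*)=\eta$. Since $R\kappa\le|b_n(0)|\le Cn^2\kappa$, we have
$$n^{\mu-1}\le\tau_*\le Cn^{\mu-1}.$$
As $\mu>2$, it follows that
$$n^2\Theta_1(\tau_*)\le n^4e^{-\gamma\tau_*/n}\eta\le\eta/n. \tag{25}$$
In particular, $\Theta\le2\eta$ on $[0,\tau_*]$. Also $\int_0^{\tau_*}\Theta^2/\Theta_0\le C\eta$, because the integrand is a sum of exponentials with rates at least $1/8$ and has final value at most $4\eta$.

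**Step 1: the error terms.** Consider the maximal initial subinterval of $[0,\tau_*]$ on which
$$E\le C_0\Theta,\qquad V\le\eta^{1/2}. \tag{26}$$
For small $\eta$, Lemmas 6 and 8 apply on this interval. From (10), (11) and Young's inequality,
$$V'\le CW\le\tfrac1{16}V+C(\kappa^{1/2}+E).$$
Since $V(0)\le\kappa^{1/2}$, we obtain
$$V+W\le C(\kappa^{1/2}e^{\tau/16}+C_0\Theta),\qquad Z\le C(\kappa e^{\tau/8}+C_0^2\Theta^2). \tag{27}$$
Now $\kappa e^{\tau/8}\le R^{-1}e^{-\tau/8}\Theta_0$ and $\Theta\le(1+n^2)\Theta_0$. Hence, with our order of choices,
$$Z\le\Theta,\qquad \int_0^\tau\frac{\tilde Z}{\Theta_0}\le\eta_1:=C\big(R^{-1}+C_0^2\eta\big)+\frac1{n_0}, \tag{28}$$
and $\eta_1$ can be made as small as we wish.

**Step 2: closing the bootstrap.** Rigid rotations are isometries of $\mathcal H$ and commute with $\mathcal L_k$. Put $s(\tau)=\|(\mathrm{Id}-\Pi_n)g_n\|_{\mathcal H}$. Duhamel's formula for (21), with (6), (22) and (28), gives
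$$b_n'=\Lambda b_n+O(\tilde Z),\qquad |b_n(\tau)-e^{\Lambda\tau}b_n(0)|\le C\eta_1\Theta_0, \tag{29}$$
$$s(\tau)\le Cn^2\kappa e^{\tau/5}+C\int_0^\tau e^{(\tau-\tau')/5}\tilde Z(\tau')\,d\tau'. \tag{30}$$
Thus $E_n\le C_1\Theta$, with $C_1$ independent of $C_0$, provided $\eta_1\le1$.

For $k<n$, (7) implies
$$\nu_n\gamma'-\gamma_k\ge\Big(1-\frac1{k+1}\Big)\gamma_{k+1}-\gamma_k\ge\frac{\nu_k}{Ck}.$$
By Lemma 4, the propagator in (21) has norm at most $Ce^{\gamma_kt}$. Both exponentials in $\Theta$ have rate at least $\gamma'$. Duhamel's formula and (22) therefore give
$$\frac{E_k}{M_k}\le C\Theta_1+\frac{C(C_0+1)}{k^2}\,\frac{\nu_k}{\nu_n\gamma'-\gamma_k}\,\Theta\le\Big(C_1+\frac{C(C_0+1)}{n_0}\Big)\Theta,$$
after enlarging $C_1\ge1$ independently of $C_0$.

Choose $C_0=4C_1$. For large $n_0$ we then have $E\le C_0\Theta/2$. Also $\kappa e^{\tau_*/4}\le1$, so (27) gives
$$V\le C(\kappa^{1/4}+C_0\eta)\le\tfrac12\eta^{1/2}.$$
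Both bounds in (26) have improved. By continuity, (26)–(30) hold on all of $[0,\tau_*]$.

**Step 3: resonant transfer.** Put $\Lambda'=\Lambda_{n-1}/\nu_n$. By (7),
$$\operatorname{Re}\Lambda'\le\gamma',\qquad |\Lambda-\Lambda'|\le Cn^{\beta\mu-1}.$$
Since $\Xi_n$ has mode $-2$, it pairs to zero with $\bar{\mathbf e}_n$. Hence (21) and (23) give
$$b_{n-1}'=\Lambda'b_{n-1}+d_nb_n+O(s+\tilde Z),\qquad d_n=\frac{\nu_{n-1}}{\nu_n}\langle\mathbf e_n,\Xi_n\rangle.$$
By Lemmas 3, 4 and 8, $d_n\to d_*:=c_*\langle\mathbf e,\bar Q\rangle\ne0$.

Consider
$$z=d_nb_n-(\Lambda-\Lambda')b_{n-1}.$$
It satisfies $z'=\Lambda'z+O(s+\tilde Z)$ and $|z(0)|\le Cn^4\kappa$. The number $\gamma'-1/5$ is bounded below by a positive constant. Using (30), and then (25) and (28), we get
$$|z(\tau_*)|\le Cn^4\kappa e^{\gamma'\tau_*}+C\int_0^{\tau_*}e^{\gamma'(\tau_*-\tau)}\tilde Z\,d\tau\le C\eta_1\eta.$$
On the other hand, (29) gives $|b_n(\tau_*)|\ge(1-C\eta_1)\eta$. For small $\eta_1$ and large $n_0$, it follows that
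$$|b_{n-1}(\tau_*)|\ge\frac{|d_*|\eta}{2|\Lambda-\Lambda'|}\ge C^{-1}\eta\,n^{1-\beta\mu}\ge R.$$
The last inequality holds because $\beta\mu<1$ and $n_0$ is chosen after $R$ and $\eta$.

At time $\tau_*$ we also have $V^2\le\eta\le1$ and
$$E^{(n-1)}\le(n-1)^2E\le2C_0\eta\,(n-1)^2\le(n-1)^2.$$
Restoring the factor $I_n$, these three inequalities are exactly $(\mathrm P_{n-1})$. ∎

## 7. Proof of Theorem 1

Fix $R$ and $n_0$ as in Proposition 9, with $n_0$ also large enough that $|\bar\rho-1|\le\delta$. The stated properties of $\bar\rho$ were proved in Section 4.

Let $\rho^N$ be a symmetric solution with datum (8), and let $v^N$ be its velocity. At time zero,
$$V^2=I_{N+1},\qquad b_N=RI_{N+1},\qquad E^{(N)}\le CRI_{N+1}\le N^2I_{N+1}.$$
So $(\mathrm P_N)$ holds. By Proposition 9, for each $n_0<n\le N$, property $(\mathrm P_{n-1})$ holds at some time no later than
$$t_n:=C\sum_{k\ge n}\frac{k^{\mu-1}}{\nu_k}=Cn_0^{\alpha\mu}\sum_{k\ge n}k^{-1-(\alpha-\beta-1)\mu}.$$
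This bound does not depend on $N$. Since $\alpha>1+\beta$, it is finite and tends to zero as $n\to\infty$.

At the time when $(\mathrm P_{n-1})$ holds, Lemma 5(i) gives
$$RI_n\le|b_{n-1}|\le CI_{n-1}^{1/2}V.$$
As $V$ is nondecreasing,
$$I_{N+1}^{1/2}+\int_0^{t_n}\|v^N\cdot\nabla\varrho\|_{L^2}\,dt\ge C^{-1}I_nI_{n-1}^{-1/2}. \tag{31}$$

The data $\rho^N(0)$ converge uniformly to $\bar\rho$. By (F2), a subsequence of $\rho^N$ converges to a global solution $\rho$ with $\rho(0)=\bar\rho$. Its velocity $v$ is the limit of $v^N$ in $L^1_{loc}([0,\infty);L^2)$. Passing to the limit in (31), we obtain
$$\int_0^{t_n}\|v\cdot\nabla\varrho\|_{L^2}\,dt>0\qquad\text{for every }n>n_0.$$
The stationary velocity satisfies $\bar v\cdot\nabla\varrho=0$, and $t_n\to0$. Hence $\rho$ does not coincide with $\bar\rho$ on any interval $[0,t]$ with $t>0$.

Finally, $\rho((t-s)_+)$ is a solution that leaves $\bar\rho$ exactly at time $s$. These solutions are therefore pairwise distinct. ∎
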